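# Arithmetic progressions on elliptic curves have length at most linear in the rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bremner observed that rational points on an elliptic curve whose $x$-coordinates form an arithmetic progression tend to be linearly independent. Known results guarantee $\gg\log N$ independent points in a progression of length $N$. We prove that at least $(1/3-o(1))N$ are independent, effectively and uniformly over number fields of bounded degree. We prove a linear bound for arbitrary rational functions on curves in abelian varieties, and a quadratic bound for finite rank groups over any field of characteristic zero. We also obtain bounds polynomial in the rank for geometric progressions and for sets of bounded doubling.

## 1. Introduction

Let $P_1,\dots,P_N$ be rational points on an elliptic curve of rank $r$, with $x$-coordinates in a non-constant arithmetic progression. Bremner [Br] wrote that such points seem to "have the tendency to be linearly independent in the group of rational points". The best previous results are the following.

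* Garcia-Fritz and Pasten [GP1] proved $N\le c^{r+1}$, with $c$ depending on the $j$-invariant. The uniform Mordell–Lang theorem of Gao, Ge and Kühne [GGK] makes $c$ absolute; see [GP2].
* Harrison, Mudgal and Schmidt [HMS] obtained an effective absolute $c$. They also treated geometric progressions, consecutive squares, and finite rank groups over $\mathbb C$. Further patterns appear in [GP3].
* Choi [C2, C3], following his work [C1], proved $|X+X|\ge c^{-(r+1)}|X|^2$ for finite subsets $X$ of the image of a rank $r$ subgroup of an abelian variety.

All these bounds are exponential in the rank, so they yield only $\gg\log N$ independent points. We show that a positive proportion of the points are independent.

**Theorem 1.** *Let $E$ be an elliptic curve in Weierstrass form over a number field $K$ of degree at most $k$. Let $P_1,\dots,P_N\in E(K)$, $N\ge2$, have $x$-coordinates in a non-constant arithmetic progression. Then*
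$$\operatorname{rank}\langle P_1,\dots,P_N\rangle\ \ge\ \frac N3-c_k\sqrt N\log N,$$
*where $c_k$ is effectively computable and depends only on $k$.*

This is optimal up to the factor $3$. In particular $N\le(3+o(1))\operatorname{rank}E(K)$ as $N\to\infty$. Over $\mathbb Q$, the usual 2-descent bound then shows that $N$ is at most a constant times the logarithm of the conductor.

For the general statement, let $\Omega$ be an algebraically closed field of characteristic zero. Let $A/\Omega$ be an abelian variety of dimension at most $g$, and let $\Gamma\subset A(\Omega)$ be a subgroup of finite rank $r$.

**Theorem 2.** *Let $L$ be ample on $A$ and let $C$ be a smooth irreducible projective curve. Let $\pi:C\to A$ and $f:C\to\mathbb P^1$ be non-constant, with $\deg\pi^*L\le d$ and $\deg f\le d$. Put $\mathcal V=f(\pi^{-1}\Gamma)$.*

*(a) If a non-constant arithmetic progression of length $N$ contains at least $\delta N>0$ elements of $\mathcal V$, then*
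$$N\ll_{g,d}\ \delta^{-2}\log^2(2/\delta)\,(r+1)^2.$$

*(b) If moreover $\Omega=\overline{\mathbb Q}$, the pair $(A,L)$ is defined over a number field $K$ of degree at most $k$, and $\Gamma\subset A(K)$, then*
$$N\ll_{g,d,k,\delta}\ r+1.$$

*(c) If $\mathcal V$ contains a geometric progression of $N$ distinct nonzero terms, then*
$$N\ll_{g,d}(r+1)^2\log^2(r+2).$$

Parts (a) and (b) also apply to the values $\psi(1),\dots,\psi(N)$ of a non-constant rational function $\psi$ of bounded degree, for example to consecutive squares. To see this, replace $C$ by the normalisation of a component of $\{(P,s):f(P)=\psi(s)\}$ containing a positive proportion of the points. Thus every bound in [HMS, Theorem 1.1] becomes polynomial in the rank.

In Choi's setting we obtain the following.

**Theorem 3.** *Let $\varphi:A\to\mathbb P^m$ be finite onto its image, with $(\varphi^*\mathcal O(1))^{\dim A}\le d$. If $X\subset\varphi(\Gamma)\cap\mathbb A^m$ is finite and $|X+X|\le\kappa|X|$ with $\kappa\ge1$, then*
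$$|X|\ll_{g,d,\kappa}(r+1)^{2\lfloor\log_2\kappa\rfloor}.$$
*If $A$ and $\varphi$ are defined over a number field $K$ of degree at most $k$ and $\Gamma\subset A(K)$, then $|X|\ll_{g,d,k,\kappa}(r+1)^{\lfloor\log_2\kappa\rfloor}$.*

Choi's bound $|X|\le\kappa c^{r+1}$ remains better when $\kappa$ is large compared with $r$. We do not claim effectivity in Theorems 2 and 3. We also do not settle Bremner's other question, whether $N$ is bounded independently of the rank.

**Method.** Earlier proofs separate points by a fixed angle in the Mordell–Weil lattice, and the resulting packing bound is exponential. We instead bound the whole Néron–Tate Gram matrix from above (§2), up to an explicit term $W$ coming from the primes dividing the differences $i-j$. Over a number field, a sieve shows that the heights are large enough to dominate $W$ (§3). Over a general field, we control $W$ by averaging over differences $i-j=ab$ and treating the two factors separately (§6).

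The use of small discs in §2 is in the spirit of the regularised energies of Favre and Rivera-Letelier [FRL]. Section 3 adapts Gallagher's larger sieve [Ga]. Section 4 uses Bernoulli polynomial bounds for local heights, as Hindry and Silverman [HS] do. Theorem 2 uses the gap principle of [GGK], but Theorem 1 does not.

**Conventions.** We write $h$ for the absolute logarithmic Weil height, and $h(F)$ for the projective height of the coefficients of a polynomial $F$. The letter $v$ runs over the places of a number field containing all the data. The absolute value $|\cdot|_v$ extends a standard one on $\mathbb Q$, and $n_v$ is the local degree divided by the global degree. A *positive* matrix or form is a real symmetric positive semidefinite one.

We use two elementary facts about an irreducible $F\in\overline{\mathbb Q}[T,Y]$ of degree at most $d_0$.

* **(F1)** If $F$ involves $Y$ and $F(t,y)=0$, then $h(y)\ll_{d_0}1+h(F)+h(t)$. The same holds with the variables exchanged.
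* **(F2)** If $F$ vanishes at more than $d_0^2$ points of height at most $H$, then $h(F)\ll_{d_0}1+H$. If these points are rational, $F$ is proportional to a polynomial over $\mathbb Q$.

For (F2), Bézout's theorem shows that $d_0^2+1$ of the points determine $F$ up to a scalar among polynomials of degree at most $\deg F$. Now apply Cramer's rule.

## 2. A Bessel inequality for the height pairing

Let $C/\overline{\mathbb Q}$ be a smooth irreducible projective curve of any genus, and let $f:C\to\mathbb P^1$ have degree $e\ge1$. A *plane model* is an irreducible relation $F(f,y)=0$ with $\overline{\mathbb Q}(C)=\overline{\mathbb Q}(f,y)$.

### Splitting radii

An open disc in $\mathbb C_v$ is *split* if its analytic preimage under $f$ is a disjoint union of $e$ discs, each mapped isomorphically onto it. We call these discs *sheets*.

A *system of radii* at $t\in\overline{\mathbb Q}$ is a family $\rho_v\in(0,1]$ such that each disc $|z-t|_v<\rho_v$ is split. We require $\rho_v=1$ for almost all $v$, and $\rho_v\in p^{\mathbb Q}$ for $v\mid p$. Its *cost* is
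$$R=\sum_vn_v\log(1/\rho_v).$$

**Lemma 4.** *Let $F$ be a plane model of degree at most $d_0$. All but $O_{d_0}(1)$ values $t$ have a system of radii of cost $\ll_{d_0}1+h(F)+h(t)$.*

*Proof.* Exclude the roots $\gamma$ of the leading coefficient and of the discriminant of $F$ with respect to $Y$. At archimedean places take $\rho_v=\min(1,\min_\gamma|t-\gamma|_v)$. This costs at most $\sum_\gamma h(t-\gamma)$, which is acceptable.

Let $v$ be finite and let $y_0$ be one of the $e$ simple roots of $F(t,Y)$. Write $F(t+T,y_0+Y)=\sum c_{jl}T^jY^l$, scaled so that $c_{01}=1$. Let $\mu$ be a coefficient of largest absolute value. Substitute $T=T'/\mu^2$ and $Y=Y'/\mu$, and multiply by $\mu$. The resulting equation has integral coefficients, no constant term, and coefficient $1$ on $Y'$. It therefore has a power series solution $Y'(T')$ with integral coefficients and no constant term.

This gives a section of $f$ over $|T|_v<|\mu|_v^{-2}$. Take the least of these radii over the $e$ roots; the $e$ distinct sections split that disc. For each root, $\sum_{v\nmid\infty}n_v\log|\mu|_v$ is at most the height of the translated polynomial, which is bounded by (F1). ∎

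### The main identity

Let $P_i\in C(\overline{\mathbb Q})$, $i\in I$, be finitely many points with distinct finite values $t_i=f(P_i)$. Choose systems of radii $\rho_{i,v}$ at the $t_i$, of costs $R_i$. Call the choice *admissible* if the discs are pairwise disjoint at each archimedean place, and pairwise equal or disjoint at each finite place.

The condition at finite places can always be arranged without increasing the costs: replace each disc by the largest disc of the family containing it. If the $t_i$ are integers, capping the archimedean radii at $1/2$ gives the other condition, at an extra cost of at most $\log2$.

Assume admissibility. For finite $v$ put
$$\sigma_v(i,j)=\begin{cases}1-1/e&\text{if }P_i,P_j\text{ lie in the same sheet},\\-1/e&\text{if they lie in different sheets over the same disc},\\0&\text{if their discs differ.}\end{cases}$$
This is a positive matrix. Indeed, it is the Gram matrix of the vectors, indexed by sheets, given by the indicator of the sheet of $P_i$ minus $1/e$ times the indicator of all sheets over its disc.

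For $s\ge0$ put
$$\sigma_{v,s}(i,j)=\sigma_v(i,j)\,\mathbf 1\big[\,|t_i-t_j|_v<\rho_{i,v}\exp(-s)\,\big].$$
Within a disc the bracket defines an equivalence relation. So $\sigma_{v,s}$ is also positive, with diagonal entries at most $1$.

Define $W_{ii}=0$ and, for $i\ne j$,
$$W_{ij}=\sum_{v\nmid\infty}n_v\,\sigma_v(i,j)\log^+\frac{\rho_{i,v}}{|t_i-t_j|_v}=\sum_{v\nmid\infty}n_v\int_0^\infty\sigma_{v,s}(i,j)\,ds.\tag{1}$$

Let $D_i=P_i-\frac1ef^*(t_i)$, a $\mathbb Q$-divisor of degree zero. Let $G_{ij}=\langle D_i,D_j\rangle$ be the Néron–Tate pairing on the Jacobian, normalised by $\langle D,D\rangle=2\hat h_\Theta(D)$ for a symmetric theta divisor $\Theta$.

**Proposition 5.** *There is a positive matrix $B$ such that*
$$G+B+W=(1-1/e)\operatorname{diag}(R_i).\tag{2}$$

*Proof.* We use Néron's local symbols $(D,D')_v$ for degree zero divisors, normalised by $(D,\operatorname{div}\phi)_v=-\log|\phi(D)|_v$. They satisfy
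$$\sum_vn_v(D,D')_v=-\langle D,D'\rangle.\tag{3}$$

Let $D=\sum m_PP$ and $D'=\sum m'_PP$ be supported on the fibres over the $t_i$. Use the local parameter $z_P=f-f(P)$ at each $P$. Move each $P$ to a nearby point $\tilde P$, and define
$$(D,D')_v=\lim_{\tilde P\to P}\Big[\Big(\sum m_P\tilde P,\ D'\Big)_v+\sum m_Pm'_P\log|z_P(\tilde P)|_v\Big].$$
By the product formula, (3) remains true for this extension. See [Gr] for these facts. Write $\rho_P=\rho_{i,v}$ when $f(P)=t_i$.

*Archimedean places.* Let $u$ be the potential of $D$. It is harmonic off the support, and equals $-m_P\log|z_P|+c_P+O(|z_P|)$ near $P$. Then $(D,D)_v=\sum m_Pc_P$. By Green's formula,
$$\frac1{2\pi}\int_{C\smallsetminus\bigcup\{|z_P|<\epsilon\}}|\nabla u|^2=(D,D)_v-\sum m_P^2\log\epsilon+o(1).$$
The annuli $\epsilon<|z_P|<\rho_P$ in the sheets are disjoint. On the circle of radius $s$ about $P$, the radial derivative of $u$ has mean $-m_P/s$. By Cauchy–Schwarz, the annulus contributes at least $m_P^2\log(\rho_P/\epsilon)$. Hence the form
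$$b_v(D,D')=(D,D')_v-\sum m_Pm'_P\log\rho_P$$
is positive.

*Finite places.* The sheets are finitely many disjoint open discs in the Berkovich curve. Each has one boundary point, which is of type 2. Take a semistable vertex set containing these boundary points, and delete the vertices lying inside sheets. The result is again a semistable vertex set. It defines a semistable model in which each sheet is the residue disc of a smooth point [BPR, §§3–4]. Descend this model to a finite extension of the local field and resolve its nodes.

On the resulting regular model, the symbol of two disjoint divisors is the normalised intersection number
$$\overline D\cdot\overline{D'}-\Phi(D)\cdot\Phi(D').$$
Here $\Phi(D)$ is a vertical $\mathbb Q$-divisor such that $\overline D+\Phi(D)$ is orthogonal to every component of the special fibre [Gr]. The form $b_v(D,D')=-\Phi(D)\cdot\Phi(D')$ is positive, because the intersection form on a fibre is negative semidefinite. It does not change when points move within their sheets.

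The closures of points in different sheets do not meet. Distinct points $P,Q$ in one sheet of radius $\rho$ have intersection number $\log(\rho/|f(P)-f(Q)|_v)$. Therefore
$$(D_i,D_j)_v=b_v(D_i,D_j)+\begin{cases}(1-1/e)\log\rho_{i,v}&i=j,\\ \sigma_v(i,j)\log^+(\rho_{i,v}/|t_i-t_j|_v)&i\ne j.\end{cases}$$

Sum over all places, apply (3), and put $B_{ij}=\sum_vn_vb_v(D_i,D_j)$. ∎

### Passing to an abelian variety

Let $\pi:C\to A$ be non-constant and let $L$ be symmetric and ample. Give $A(\overline{\mathbb Q})\otimes\mathbb R$ the norm $|w|^2=\hat h_L(w)/\deg\pi^*L$. Put $w_i=\pi_*D_i$, and let $G^A$ be the Gram matrix of the $w_i$.

Let $L_J$ be the pullback of $L$ to the Jacobian. The eigenvalues of its Hermitian form relative to that of $\Theta$ are nonnegative. By Poincaré's formula their sum is $\deg\pi^*L$. So $(\deg\pi^*L)\Theta-L_J$ is nef, and $G-G^A$ is positive. Thus
$$G^A+B'+W=(1-1/e)\operatorname{diag}(R_i)\quad\text{with }B'\text{ positive}.\tag{4}$$

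The fibres of $f$ are linearly equivalent, so $w_i-\pi(P_i)$ does not depend on $i$. If the $\pi(P_i)$ generate a group of rank at most $r$, then $G^A$ has rank at most $r+1$.

If the discs are pairwise disjoint at every place, then $W=0$, and all eigenvalues of $G^A$ are at most $\max R_i$. In that case we obtain the Bessel inequality
$$\sum_i|w_i|^2\le(r+1)\max_iR_i.\tag{5}$$

## 3. Long progressions force large height

**Proposition 6.** *Let $F\in\overline{\mathbb Q}[T,Y]$ be irreducible of degree at most $d_0$, with $\deg_YF\ge2$. Let $[K:\mathbb Q]\le k$. Suppose that $I\subset\mathbb Z\cap[-N,N]$ has at least $\delta N$ elements, and that for each $i\in I$ there is $y_i\in K$ with $F(i,y_i)=0$. Then*
$$N\ll_{d_0,k,\delta}1+h(F),$$
*with an effective constant.*

*Proof.* We may assume $N$ is large. Put $H=h(F)+\log N$. It suffices to prove $N\ll H$. By (F1), $h(y_i)\ll H$.

*Reduction to $\mathbb Q$.* Choose a basis $\omega_1,\dots,\omega_m$ of the $\mathbb Q$-span of the $y_i$ from among the $y_i$. Choose automorphisms $\tau_1,\dots,\tau_m$ of $\overline{\mathbb Q}$ such that the matrix $(\tau_a\omega_l)$ is invertible. The points $(i,\tau_1y_i,\dots,\tau_my_i)$ lie on the algebraic set
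$$F^{\tau_a}(T,Y_a)=0\qquad(1\le a\le m).$$
This set has bounded degree and finite fibres over the $T$-line. So one irreducible curve $Z$ in it contains $\gg N$ of these points.

Introduce linear coordinates $c_l$ by $Y_a=\sum_lc_l\,\tau_a\omega_l$. At our points the $c_l$ are rational, and by Cramer's rule they have height $\ll H$. They cannot all be rational functions of $T$ on $Z$, since $F^{\tau_1}$ has no root in $\overline{\mathbb Q}(T)$.

So for some $l$, the image of $Z$ under $(T,c_l)$ is an irreducible plane curve of bounded degree, with degree $e\ge2$ over the $T$-line. By (F2) it has an equation over $\mathbb Z$ with coefficients of logarithmic size $O(H)$. Multiplying the second variable by the leading coefficient makes the equation monic.

After renaming, we may thus assume that $F\in\mathbb Z[T,Y]$ is absolutely irreducible and monic of degree $e\ge2$ in $Y$, with coefficients of logarithmic size $O(H)$. The $y_i$ are now integers. Let $\Delta(T)$ be the discriminant of $F$, and discard its roots from $I$. We still have $n=|I|\gg N$.

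*An upper bound.* Take the radii of Lemma 4. When $v\mid p$ and $p\nmid\Delta(i)$, Hensel's lemma allows us to increase $\rho_{i,v}$ to $1$, and the sheets are then distinguished by the reduction of $y$. Make the radii admissible. Summing all entries of (2) gives
$$\sum_{i,j}W_{ij}\ll NH.\tag{6}$$

*A lower bound.* Call $p$ *good* if $F\bmod p$ is absolutely irreducible and $\Delta\bmod p\ne0$. By Noether's irreducibility forms [Sch, Ch. V, §2], the other primes divide a nonzero integer of logarithmic size $O(H)$. Splitting at $p=H$ gives
$$\sum_{p\text{ bad}}\frac{\log p}p\le\log H+O(1).\tag{7}$$

For all $v\mid p$ and all $s$, positivity gives $\sum_{i\ne j}\sigma_{v,s}(i,j)\ge-n$. This sum vanishes once $\exp(s)$ is at least the largest power of $p$ not exceeding $2N$. By Chebyshev's bound, these terms $-n$ contribute $O(N^2)$ in total to the sum of (1).

We improve the bound when $p\le N$ is good and $0<s<\log p$. Let $m_a$ count the $i\in I$ with $i\equiv a\pmod p$, and let $m_{a,b}$ count those which also have $y_i\equiv b$. Put
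$$V_p=\sum_am_a^2-n^2/p\ \ge0.$$
Each class $a$ with $\Delta(a)\not\equiv0$ is a block of $\sigma_{v,s}$. Together these classes contain $n-O(N/p)$ indices, and the entries of their blocks sum to
$$\sum_{a:\,\Delta(a)\not\equiv0}\Big(\sum_bm_{a,b}^2-\frac{m_a^2}e\Big).$$
By Weil's bound, at most $p+O(\sqrt p)$ pairs $(a,b)$ occur. By Cauchy–Schwarz, for $p$ larger than a constant the displayed sum is at least
$$\frac{3n^2}{4p}-\frac12\Big(\frac{n^2}p+V_p\Big)=\frac{n^2}{4p}-\frac{V_p}2.$$
The other blocks have nonnegative sums, and removing the diagonal costs at most $n$, as before.

Since $\sum_{p\mid i-j}\log p\le\log2N$ for $i\ne j$, Mertens' estimate gives
$$\sum_{p\le N}V_p\log p\le n^2\log2N+n\sum_{p\le N}\log p-n^2\sum_{p\le N}\frac{\log p}p\ll N^2.$$
Combining these bounds with (1) and (7), we get
$$\sum_{i,j}W_{ij}\ge\frac{n^2}4\log\frac NH-O(N^2).$$
With (6) this gives $\log(N/H)\le O(1+H/N)$. Hence $N\ll H$. ∎

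## 4. Proof of Theorem 1

We may assume $N$ is large. Write $x(P_i)=a+bi$, complete the square, and substitute $x=a+bt$. Over $K(\sqrt b)$ the curve becomes
$$y^2=(t-\gamma_1)(t-\gamma_2)(t-\gamma_3),\qquad t(P_i)=i.$$
Put $H=\sum_lh(\gamma_l)$. Proposition 6 gives
$$H\gg_kN.\tag{8}$$

Discard the at most three indices equal to some $\gamma_l$, and apply §2 with $f=t$ and $e=2$. The class of $D_i$ in $E\otimes\mathbb Q$ is $P_i$. So the rank $r$ of $G$ is the rank in the theorem. Also $G_{ii}=2\hat h(P_i)$, where $\hat h$ is the canonical height attached to the divisor $(O)$.

### Upper bound for the trace

Take $\rho_{i,v}=\epsilon_v\min(1,\min_l|i-\gamma_l|_v)$, with $\epsilon_v=1/2$ at archimedean places and $\epsilon_v=|4|_v$ at finite places. These discs are split, by the binomial series for the square root. After making them admissible we have
$$R_i\le\sum_lh(i-\gamma_l)+O(1)\le H+O(\log N).$$

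By (1), $|W_{ij}|\le\log N$. Let $\Pi$ be the orthogonal projection onto the image of $G$. Multiply (2) by $\Pi$ and take traces. We have $\operatorname{tr}(\Pi B)\ge0$, and $|\operatorname{tr}(\Pi W)|\le\sqrt r\,N\log N$ by Cauchy–Schwarz. Since $r\le N$,
$$\operatorname{tr}G\le\frac{rH}2+O(N^{3/2}\log N).\tag{9}$$

### Lower bound for the trace

**Lemma 7.** *Let $2P\ne O$. For each $v$, let $s_{1,v}\le s_{2,v}\le s_{3,v}$ be the numbers $|t(P)-\gamma_l|_v$ in increasing order. Then, with an absolute constant,*
$$2\hat h(P)\ge\sum_vn_v\Big(\frac23\log s_{2,v}+\frac16\log s_{3,v}\Big)-O(1).$$

*Proof.* Fix $v$ and let $\lambda$ be the Néron local height, normalised as in [Si, Ch. VI]. Write $O_v(1)$ for a quantity that is absolutely bounded if $v\mid2\infty$ and zero otherwise. We use two standard facts from that chapter.

First, with $\Delta$ the discriminant of the equation,
$$\lambda(P+Q)+\lambda(P-Q)=2\lambda(P)+2\lambda(Q)-\log|t(P)-t(Q)|_v+\tfrac16\log|\Delta|_v.\tag{10}$$

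Second, there are $J\ge0$ and a homomorphism $\beta:E(\mathbb C_v)\to\mathbb R/\mathbb Z$ such that
$$\lambda(Q)\ge\tfrac J2\,\mathrm B_2(\beta(Q))-O_v(1)\qquad(Q\ne O).\tag{11}$$
Here $\mathrm B_2(x)=x^2-|x|+\frac16$ for $|x|\le\frac12$. For potentially good reduction take $J=0$. Otherwise write $E=\mathbb C_v^\times/q^{\mathbb Z}$, with $|q|\le\exp(-\pi\sqrt3)$ in the archimedean case. Take $J=-\log|q|_v$ and $\beta(u)=\log|u|_v/\log|q|_v$. Then (11) follows from the explicit formulas for $\lambda$, and $\beta$ takes the values $0,\frac12,\frac12$ on the points of order two.

Let $T_l=(\gamma_l,0)$. Summing (10) over the three pairs of these points gives $\sum_l\lambda(T_l)=-\log|2|_v$. The main terms in (11) for the three $T_l$ sum to zero. Hence
$$\lambda(T_l)=\tfrac J2\,\mathrm B_2(\beta(T_l))+O_v(1).$$

Put $\mu_l=\lambda(P+T_l)-\lambda(T_l)$, and let $x\in[0,\frac12]$ be the distance from $\beta(P)$ to $0$. By (11), up to $O_v(1)$, two of the $\mu_l$ are at least $\frac J2x^2$, and all three are at least $\frac J2(x^2-x)$. So their median and minimum satisfy
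$$\lambda(P)+4\mu_{\rm med}+\mu_{\min}\ge\tfrac J2\big(6x^2-2x+\tfrac16\big)-O_v(1)=3J\big(x-\tfrac16\big)^2-O_v(1).$$

By (10), $\log|t(P)-\gamma_l|_v=2\lambda(P)-2\mu_l+\frac16\log|\Delta|_v$. Therefore
$$2\lambda(P)-\tfrac23\log s_{2,v}-\tfrac16\log s_{3,v}+\tfrac5{36}\log|\Delta|_v=\tfrac13\big(\lambda(P)+4\mu_{\rm med}+\mu_{\min}\big)\ge-O_v(1).$$
Sum over $v$ and use the product formula. ∎

For $s_1\le s_2\le s_3$ we have
$$\tfrac23\log s_2+\tfrac16\log s_3\ge\tfrac16\sum_l\log^+s_l-\log^+(1/s_2).$$
So Lemma 7 gives
$$G_{ii}\ge\frac H6-O(\log N)-\sum_{l<m}\sum_vn_v\log^+\frac1{\max(|i-\gamma_l|_v,|i-\gamma_m|_v)}.\tag{12}$$

We sum the last term over $i$. Fix $l$, $m$ and $v$, and let $i_v$ be an index $v$-adically closest to $\gamma_l$. For $i=i_v$ the maximum is at least $|\gamma_l-\gamma_m|_v$. For $i\ne i_v$ it is at least $|i-i_v|_v$. At archimedean places, both bounds are to be halved.

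At a finite place, $\prod_{i\ne i_v}|i-i_v|_v\ge|N!|_v$. So for each pair $l<m$ the sum over $i$ and $v$ is at most $h(\gamma_l-\gamma_m)+\log N!+O(N)$. Thus (12) yields
$$\operatorname{tr}G\ge\frac{NH}6-O(H+N\log N).$$

Compare this with (9), divide by $H/2$, and use (8). We obtain $r\ge N/3-O_k(\sqrt N\log N)$. Every constant used is effective. ∎

## 5. Height lower bounds in general

In §§5–6, implied constants depend on $g$ and $d$. In case (b) they may also depend on $k$ and $\delta$. Write $h^+(A)=\max(1,h_{\rm Fal}(A))$, with $h_{\rm Fal}$ the stable Faltings height. We quote two results.

**Gap principle** ([GGK, Theorem 1.2], for curves). Let $A/\overline{\mathbb Q}$ have dimension at least $2$, let $L$ be symmetric and ample, and let $Z\subset A$ be an irreducible curve such that $Z-Z$ generates $A$. There are $c_1,c_2>0$, depending only on $\dim A$ and $\deg_LZ$, such that at most $c_2$ points $P\in Z(\overline{\mathbb Q})$ satisfy $\hat h_L(P)\le c_1h^+(A)$.

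**Height comparison.** Let $(A,L)$ be a principally polarised abelian variety of dimension at most $g$ over a number field, with $L$ symmetric. Over an extension of bounded degree there is a projective embedding $\iota$, of bounded ambient dimension and given by a bounded multiple of the polarisation, such that
$$h(\iota(P))\ll\hat h_L(P)+h^+(A).\tag{13}$$
To obtain it, fix a symmetric projective embedding of the universal abelian scheme with level 3 structure. Then apply the Silverman–Tate estimate [DGH, Theorem A.1] and Faltings' comparison of the moduli height with $h_{\rm Fal}$ [FC, Ch. V, §4].

### Reductions

In Theorem 2, compose $f$ with an affine transformation. We then have $I\subset\{1,\dots,N\}$ and points $P_i\in\pi^{-1}\Gamma$, $i\in I$, with $f(P_i)=t_i$. In the *additive case* $t_i=i$. In the *multiplicative case* $t_i=q^i$ and $I=\{1,\dots,N\}$.

We may assume $n=|I|=\delta N$, with $\delta=1$ in the multiplicative case. We may also assume
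$$n\ge c_0\sqrt N\tag{14}$$
for a large constant $c_0$, since otherwise $N\le c_0^2\delta^{-2}$.

From now on we use only that the $\pi(P_i)$ generate a group of rank at most $r$. Spread the data out over a finitely generated $\overline{\mathbb Q}$-algebra, and specialise at a closed point of a suitable dense open set. This preserves the degrees and the distinctness of the $t_i$, and cannot increase the rank. So we may take $\Omega=\overline{\mathbb Q}$.

Translate $\pi$ by one of the points $-\pi(P_i)$, and replace $A$ by the abelian subvariety generated by $\pi(C)$. It has bounded degree, and so has an isogeny of bounded degree to a principally polarised variety whose polarisation pulls back to that of $L$ [GGK, §2]. We may therefore assume that $L$ is symmetric and principal.

In case (b) these steps need only an extension of $K$ of bounded degree. Indeed, abelian subvarieties are defined over $K(A[3])$ by [Sb], and the kernel of the isogeny has bounded order.

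Finally, replace $C$ by the normalisation of its image in $A\times\mathbb P^1$. The function field of $C$ is then generated over $\overline{\mathbb Q}(f)$ by affine coordinates of $\iota\circ\pi$. Some linear combination $y$ of these coordinates, with bounded integer coefficients, is a primitive element. This gives a plane model $F$ of degree at most $d_0\ll1$. Since $C$ has positive genus, $\deg_YF\ge2$ and $F$ involves $T$.

Put $h_N=\log N$ in the additive case and $h_N=Nh(q)$ in the multiplicative case. Let $w_i$ be as in §2.

**Proposition 8.** *After shifting the indices within $[-N,N]$ and renormalising $f$ accordingly, there are $\eta\gg1$ and a plane model $F$ of bounded degree such that:*

1. *$|w_i|^2\ge\eta$ for at least $n/2$ indices;*
2. *$1+h(F)+h_N\ll\eta\log(2/\delta)$;*
3. *in case (b), all but $O(1)$ of the values $y(P_i)$ lie in one number field of bounded degree.*

*Proof.* Let $\eta$ be a median of the numbers $|w_i|^2$. Then (1) holds, and the set $I_0$ of indices with $|w_i|^2\le\eta$ has at least $n/2$ elements. Translate $\pi$ so that it vanishes at one $P_i$ with $i\in I_0$. This does not change the $w_i$, and now $\hat h_L(\pi(P_i))\ll\eta$ for $i\in I_0$. Choose $y$ and $F$ as above, after this translation. Then (3) holds.

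*Step 1: $h^+(A)\ll\eta$.* If $\dim A\ge2$, apply the gap principle to $\pi(C)$. This suffices because $n$ is large and the fibres of $\pi$ have bounded size.

Suppose $\dim A=1$. There is $m\ge1$ for which the number of pairs $i,i+m\in I_0$ exceeds any prescribed constant, if $c_0$ is large enough. In the additive case this follows from (14) by counting differences. In the multiplicative case $I_0$ has density at least $1/2$, and we can take $m\le3$.

The pairs $(P_i,P_{i+m})$ lie on the curve in $C\times C$ given by $f(Q)=f(P)+m$, or by $f(Q)=q^mf(P)$. This curve has at most $d$ components. Let $C'$ be the normalisation of one of them. Both projections $p_1,p_2:C'\to C$ are surjective, and the image $Z$ of $C'$ in $A^2$ has bounded degree.

We claim that $Z$ is not a translate of an elliptic curve. Let $\omega$ be the pullback to $C$ of a nonzero invariant differential on $A$. Let $\theta=df$ in the additive case and $\theta=df/f$ in the multiplicative case, so that $p_1^*\theta=p_2^*\theta$.

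The nonzero function $\phi=\omega/\theta$ vanishes at the poles of $\theta$, so it has a pole. Let $\Sigma$ be the image under $f$ of its poles. This is a nonempty subset of $\mathbb G_a$, respectively $\mathbb G_m$. It consists of branch points of $f$, so $|\Sigma|\ll1$.

If $Z$ were a translate of an elliptic curve, we would have $p_2^*\omega=c\,p_1^*\omega$ with $c\ne0$. Then $\phi\circ p_2=c\,\phi\circ p_1$, and $\Sigma$ would be stable under $z\mapsto z+m$, respectively $z\mapsto q^mz$. Orbits of the first map are infinite, and orbits of the second have at least $N/3$ elements. This proves the claim.

Hence each $Z-Z$ generates $A^2$. Apply the gap principle to a component containing many of the pairs. Since $h_{\rm Fal}(A^2)=2h_{\rm Fal}(A)$, we get $h^+(A)\ll\eta$. In particular $\eta\gg1$.

*Step 2: the height of $F$.* Discard $O(1)$ indices from $I_0$. By (13) and Step 1, $h(y(P_i))\ll\eta$ for the remaining $i\in I_0$. Some interval of length $O(1/\delta)$ contains more than $d_0^2$ of them. Shift the indices so that one of these is $0$, translating or rescaling $f$ and changing $F$ accordingly.

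On this interval $h(t_i)\ll h_0$, where $h_0=\log(2/\delta)$ in the additive case and $h_0=h(q)$ in the multiplicative case. By (F2),
$$h(F)\ll\eta+h_0.$$
By (F1), $h(t_i)\ll\eta+h_0$ for every $i\in I_0$. Some such index has $|i|\ge n/5$.

In the additive case this gives $\log N\ll\eta+\log(2/\delta)$. In the multiplicative case it gives $Nh(q)\ll\eta+h(q)$, so $Nh(q)\ll\eta$ because $N$ is large. In both cases (2) follows. ∎

## 6. Proof of Theorem 2

Let $I'$ be the set of indices with $|w_i|^2\ge\eta$ that are not excluded by Lemma 4. Then $n'=|I'|\ge n/3$. Since $h(t_i)\le h_N$, Lemma 4 and Proposition 8 give radii with
$$R:=\max_{i\in I'}R_i\ll\eta\log(2/\delta).\tag{15}$$

### Part (b)

Propositions 6 and 8 give $N\ll1+h(F)\ll\eta$. Cap the archimedean radii at $1/2$, and the radii at each finite $v$ at $|\operatorname{lcm}(1,\dots,N)|_v$. The discs become pairwise disjoint at every place, and the costs increase by $O(N)\ll\eta$. Now (5) gives $n'\eta\ll(r+1)\eta$. Hence $N\ll r+1$. ∎

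### Part (a)

Make the radii admissible; (15) still holds. All matrices below are indexed by $I'$. Let $U$ be the Gram matrix of the unit vectors $w_i/|w_i|$.

Put $M=\lfloor\sqrt N\rfloor$ and $\tau(a)=\max(0,1-|a|/M)$, so that $\sum_{a\ne0}\tau(a)=M-1$. For $0<|a|<M$ and a matrix $X$, define
$$S_a(X)=\sum_{b\ne0}\tau(b)\sum_{i:\ i,\,i+ab\in I'}U_{i,i+ab}\,X_{i,i+ab}.$$
With $I_x=I'\cap\{x,x+a,\dots,x+(M-1)a\}$, we have
$$S_a(X)+\operatorname{tr}X=\frac1M\sum_{x\in\mathbb Z}\ \sum_{i,j\in I_x}U_{ij}X_{ij}.\tag{16}$$
The trace of a product of two positive matrices is nonnegative. Hence
$$S_a(X)\ge-\operatorname{tr}X\qquad\text{if }X\text{ is positive}.\tag{17}$$

*Lower bound.* Since $U$ has rank at most $r+1$, Cauchy–Schwarz on eigenvalues gives $\sum_{i,j\in I_x}U_{ij}^2\ge|I_x|^2/(r+1)$. Also $\sum_x|I_x|=Mn'$, and at most $N+M^2\le2N$ of the sets $I_x$ are nonempty. As $U_{ij}G^A_{ij}\ge\eta U_{ij}^2$, (16) gives
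$$S_a(G^A)\ge\eta\,S_a(U)\ge\eta\,n'\Big(\frac{Mn'}{2N(r+1)}-1\Big).\tag{18}$$

*Upper bound.* For nonzero integers $a,b$ define
$$X^{(a)}=\sum_{v\nmid\infty}n_v\int_0^{-\log|a|_v}\sigma_{v,s}\,ds,\qquad Y^{(b)}_{ij}=\sum_{v\nmid\infty}n_v\,\sigma_v(i,j)\log^+\frac{\rho_{i,v}}{|b|_v}.$$
Both matrices are positive; for the second, recall that $\rho_{i,v}$ is constant on each block of $\sigma_v$. Their diagonal entries are at most $\log|a|$ and $\log|b|$ respectively.

Suppose $j-i=ab$, and split the integral in (1) at $s=-\log|a|_v$. Since $|i-j|_v=|a|_v|b|_v$, the part beyond this point equals $\sigma_v(i,j)\log^+(\rho_{i,v}/|b|_v)$. Thus
$$W_{i,i+ab}=X^{(a)}_{i,i+ab}+Y^{(b)}_{i,i+ab}.$$
In the first term we sum over $b$ first, and in the second over $a$ first. By (17),
$$\sum_{a\ne0}\tau(a)S_a(W)=\sum_{a\ne0}\tau(a)S_a(X^{(a)})+\sum_{b\ne0}\tau(b)S_b(Y^{(b)})\ge-2(M-1)\,n'\log M.$$

The functional $S_a$ vanishes on diagonal matrices, so (4) gives $S_a(G^A)=-S_a(B')-S_a(W)$. It also gives $\operatorname{tr}B'\le n'R$. Using (17) once more,
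$$\sum_{a\ne0}\tau(a)S_a(G^A)\le(M-1)\,n'(R+\log N).$$

Compare this with (18). By (15) and Proposition 8,
$$\frac{Mn'}{2N(r+1)}\le1+\frac{R+\log N}\eta\ll\log(2/\delta).$$
Hence $\delta\sqrt N\ll(r+1)\log(2/\delta)$. ∎

### Part (c)

Again put $M=\lfloor\sqrt N\rfloor$. Some interval of $M$ consecutive integers contains $\gg M$ elements of $I'$; keep only these. Put
$$\epsilon_v=\min\Big(1,\min_{1\le m\le M}|q^m-1|_v\Big).$$

The Vandermonde determinant $V=\det(q^{jl})_{0\le j,l<2M}$ is nonzero, since $2M\le N$. Given $1\le m\le M$, subtract row $j-m$ from row $j$ for $j=2M-1,\dots,M$, in that order. Each entry of these $M$ rows becomes $q^m-1$ times a sum of fewer than $2M$ powers of $q$, with exponents between $0$ and $4M^2$. Hence
$$|V|_v\le c_v\,\epsilon_v^M\max(1,|q|_v)^{8M^3},$$
where $c_v=(2M)!\,(2M)^M$ at archimedean places and $c_v=1$ otherwise. The product formula gives
$$\sum_vn_v\log(1/\epsilon_v)\ll M^2h(q)+\log M\ll\eta+\log N.$$

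Cap each radius at $\epsilon_v\min(|q|_v,|q|_v^{-1})^N$, halving this cap at archimedean places. The discs about the retained $q^i$ become pairwise disjoint, and their costs are $\ll\eta+\log N$. By (5),
$$M\eta\ll(r+1)(\eta+\log N).$$
As $\eta\gg1$, we get $\sqrt N\ll(r+1)\log N$, which proves (c). ∎

## 7. Proof of Theorem 3

Put $s=\lfloor\log_2\kappa\rfloor$. We use the Freiman–Bilu theorem in the form of Green and Tao [GT], with their parameter $\varepsilon$ small in terms of $\kappa$. It says that $X$ is covered by $O_\kappa(1)$ translates of a generalised arithmetic progression of dimension at most $s$, whose side lengths have product at most $|X|$.

If $s=0$ we are done. Otherwise one translate contains at least $\delta|X|$ points of $X$, with $\delta\gg_\kappa1$. Its longest side has length $N\ge(\delta|X|)^{1/s}$. This translate is a union of at most $|X|/N$ ordinary progressions of length $N$, so one of them contains at least $\delta N$ points of $X$. We may assume $N$ is large. That progression is then non-constant and spans a line $\ell$.

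Let $L=\varphi^*\mathcal O(1)$, which is ample. The set $\varphi^{-1}(\ell)$ has dimension at most one and is cut out by sections of $L$. By Bézout's inequality, the $L$-degrees of its components sum to at most $d$. So one curve among them contains points of $\Gamma$ above at least $\delta N/d$ terms of the progression.

Let $C$ be the normalisation of this curve, and let $f$ be $\varphi$ followed by an affine coordinate on $\ell$. Theorem 2 gives $N\ll(r+1)^2$ in general, and $N\ll r+1$ in the number field case. Since $|X|\le N^s/\delta$, Theorem 3 follows. ∎
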